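\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[round]{natbib}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\ind}[1]{\mathbf{1}_{\{#1\}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{\sc Markov Flows with a Given Invariant Measure and the Euler
Equation with White Noise Vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the two-dimensional Euler equation on the torus, with white
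noise vorticity, has a solution which is a stationary, time-homogeneous
Markov process. In particular its Liouville operator has an extension
which generates a positivity preserving semigroup leaving the enstrophy
measure invariant. This follows from a selection theorem for
divergence-free vector fields in finite or infinite dimension, which
assumes neither continuity of the field nor uniqueness of its integral
curves. The theorem also covers the modified surface quasi-geostrophic
equations and Newton's equations with an integrable force. We do not
decide whether the Euler dynamics can be chosen deterministic.
\end{abstract}

\section{Introduction}

Let $b$ be a vector field which is divergence-free with respect to a
probability measure $\mu$. We consider the problem of finding a
time-homogeneous Markov process $(X_t)$ such that
\begin{equation}\label{eq:problem}
 X_t=X_0+\int_0^t b(X_s)\,\dd s,\qquad X_t\sim\mu\quad\text{for all }t.
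\end{equation}
For a Lipschitz field, the flow of $b$ started from $\mu$ does this. For
a field which is only integrable, processes satisfying
\eqref{eq:problem} still exist, but they are obtained as weak limits,
and the Markov property does not pass to such limits. The example we
have chiefly in mind is the Euler equation on $\T^2$, with $\mu$ the law
of white noise vorticity.

We solve the problem for every field which has \emph{local clocks}.
Roughly, this means that outside an exceptional set, which solutions do
not meet, the state space is covered by regions in each of which some
function increases along $b$. The condition is introduced, with two
classes of examples, in Section~\ref{sec:clocks}. In
Section~\ref{sec:main} we prove the selection theorem. We cut a
stationary solution into its passages through these regions and run each
passage on the local clock. The time parameter then becomes a function
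of the position, so that a time-inhomogeneous Markov selection is good
enough. After making this selection we restore the original speed and
join the passages up again. In Section~\ref{sec:euler} we show that the
Euler field has local clocks, although its components are defined only
almost everywhere. This gives our principal application,
Theorem~\ref{thm:euler}.

\subsection{Motivation}

\citet{ARH79} showed that the enstrophy measure, that is, white noise, is
infinitesimally invariant for the periodic Euler equation. The question
since then has been whether it is invariant for an actual dynamics.
Self-adjoint extensions of the Liouville operator give unitary groups,
but these are not known to preserve positivity; see \citet{AF02} and
\citet{Gr20} for this operator and the open question of its essential
self-adjointness. On the other hand, \citet{AC90} constructed solutions
of \eqref{eq:problem} by compactness. \citet{Fl18} obtained such
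solutions from point vortices, \citet{DFR17} solved the associated
continuity equation, and \citet{NPST18} and \citet{FS19} treated the
modified surface quasi-geostrophic equations. \citet{AFS23} give a
general form of these existence results, and obtain a flow when
solutions are assumed to be unique. Without such an assumption, these
constructions provide positivity but no semigroup property. As far as we
know, Theorem~\ref{thm:euler} is the first result to provide both.

The strongest form of the question asks for a group of measure-preserving
transformations, and is recorded as open by \citet{GP21}. We settle the
form in which transformations are replaced by Markov kernels. The
deterministic form, and uniqueness, are not settled here. For general
fields with local clocks, kernels cannot be avoided
(Remark~\ref{rem:sharp}).

The usual tool for restoring the Markov property is the selection
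theorem of \citet{Kr73}; for transport equations see \citet{KMW19}. It
optimises separately from each starting point, and so gives no control
of the invariant measure. Markov representations with prescribed
marginals have been constructed on the real line \citep{Ke72,BJ22}, under
a uniqueness hypothesis \citep{BCR26}, and for time-dependent fields
which are singular over a countable set of times \citep{Pi26}. None of
these results is known to apply to the Euler field.

\section{Divergence-free fields and local clocks}\label{sec:clocks}

Let $E=\R^I$, with $I$ finite or countable, carry the product topology.
Let $\mu$ be a Borel probability measure on $E$, and let
$b=(b_k)_{k\in I}$ be a Borel vector field with $b_k\in L^1(\mu)$ for
every $k$. Write $\cD$ for the bounded $C^1$ functions of finitely many
coordinates with bounded gradient. The \emph{Liouville operator} is
$Lf=\sum_kb_k\partial_kf$, and $b$ is \emph{divergence-free} if
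\[
 \int Lf\,\dd\mu=0,\qquad f\in\cD .
\]
We assume this throughout. Integral curves are understood coordinate by
coordinate, in integrated form. A \emph{stationary solution} is a
stationary process $(X_t)_{t\in\R}$ with $X_0\sim\mu$ whose paths are
integral curves of $b$. It is a \emph{Markov flow} if, in addition,
$(X_t)_{t\le0}$ and $(X_t)_{t\ge0}$ are conditionally independent given
$X_0$.

For a Markov flow put $P_tf(X_0)=\E[f(X_t)\,|\,X_0]$, $t\geq0$. These
operators preserve positivity, constants and $\mu$. By stationarity and
the Markov property $P_sP_t=P_{s+t}$. By continuity of paths the
semigroup is strongly continuous on $L^p(\mu)$ for $1\le p<\infty$.
Moreover
\begin{equation}\label{eq:generator}
 P_tf-f=\int_0^tP_sLf\,\dd s,\qquad f\in\cD,
\end{equation}
so its generator in $L^p(\mu)$ extends $L$ whenever all $b_k$ lie in
$L^p(\mu)$.

We shall use the following standard compactness property. Given a weakly
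continuous family $(\nu_r)_{0\le r\le1}$ of probability measures on $E$
and a Borel field $c(r,y)$ such that
\begin{equation}\label{eq:integrable}
 \int_0^1\!\!\int|c_k(r,y)|\,\nu_r(\dd y)\,\dd r<\infty,\qquad k\in I,
\end{equation}
let $\cC(\nu,c)$ be the set of laws on $C([0,1],E)$ under which the
canonical process $Y$ is an integral curve of $c$ and $Y_r\sim\nu_r$ for
every $r$.

\begin{lemma}\label{lem:compact}
The set $\cC(\nu,c)$ is compact for weak convergence.
\end{lemma}

\begin{proof}
By de la Vall\'ee Poussin's theorem, \eqref{eq:integrable} remains true
with $\Phi_k(|c_k|)$ in place of $|c_k|$, for some superlinear $\Phi_k$.
Thus $\int_0^1\Phi_k(|\dot Y^k_r|)\,\dd r$ has the same finite mean under
all the laws considered. The law of $Y_0$ is fixed, so tightness follows
from the Arzel\`a--Ascoli theorem. The laws with marginals $(\nu_r)$ form
a closed set. On this set the functionals
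\[
 Q\mapsto Q\Big[1\wedge\Big|Y^k_r-Y^k_0-\int_0^rc_k(s,Y_s)\,\dd s\Big|\Big]
\]
are continuous: approximating $c_k$ in $L^1(\nu_s(\dd y)\dd s)$ by bounded
continuous functions approximates them uniformly. Their common zero set
is $\cC(\nu,c)$.
\end{proof}

The superposition principle \citep[Theorem~7.1]{AT14} states that
$\cC(\nu,c)$ is non-empty if \eqref{eq:integrable} holds and
$\frac{\dd}{\dd r}\nu_r(f)=\nu_r(\sum_kc_k\partial_kf)$, in the sense of
distributions, for all $f\in\cD$. Applied to the constant family $\mu$,
it gives a solution of \eqref{eq:problem} on each interval $[-2n,2n]$.
Shift this solution by an independent time uniform on $[-n,n]$, and let
$n\to\infty$ along a subsequence, using Lemma~\ref{lem:compact} on each
bounded interval. We conclude that a stationary solution always exists.

Next we enlarge the domain of $L$. Suppose that $f_n\in\cD$, and that
$f_n\to0$ and $Lf_n\to\varphi$ in $L^1(\mu)$. For $g\in\cD$,
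\[
 \int g\,\frac{Lf_n}{1+f_n^2}\,\dd\mu=-\int\arctan(f_n)\,Lg\,\dd\mu\to0,
\]
whence $\varphi=0$. So $L$ is closable in $L^1(\mu)$. We keep the letter
$L$ for the closure and write $W$ for its domain, a Banach space with
norm $\|f\|_W=\|f\|_1+\|Lf\|_1$. By approximation, if
$f_1,\dots,f_n\in W$ and $F\in C^1(\R^n)$ has bounded gradient, then
$F(f_1,\dots,f_n)\in W$ and the chain rule holds. By the chain rule and
dominated convergence, for finitely or countably many $f_l\in W$ with
values in $[0,1]$,
\begin{equation}\label{eq:product}
 \Big\|1-\prod_lf_l\Big\|_W\le\sum_l\|1-f_l\|_W ,
\end{equation}
the product being in $W$ when the right side is finite.

\begin{definition}
A function $\chi\in W$ \emph{carries a clock} if there is $h\in W$ with
$Lh>0$ $\mu$-a.e.\ on $\{\chi\ne0\}$. The field $b$ \emph{has local
clocks} if the constant $1$ is a limit in $W$ of finite sums of
functions which carry a clock.
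\end{definition}

The use of the norm of $W$ is in the spirit of the flux criterion of
\citet{Ai78} for a flow to avoid a set. The following partition of unity
is convenient for checking the condition. Given an integer $M$ and $K>0$,
take a smooth $\vartheta:\R\to[0,1]$ equal to $0$ on $(-\infty,K]$ and to
$1$ on $[K+1,\infty)$. List the functions $z\mapsto\vartheta(\pm z_i)$ on
$\R^M$ as $\vartheta_1,\dots,\vartheta_{2M}$, and set
\begin{equation}\label{eq:psi}
 \psi_l=\vartheta_l\prod_{l'<l}(1-\vartheta_{l'}),\qquad
 \psi=\sum_{l=1}^{2M}\psi_l=1-\prod_{l=1}^{2M}(1-\vartheta_l).
\end{equation}
Each $\psi_l$ has bounded gradient and vanishes outside one of the
half-spaces $\{\pm z_i>K\}$, and $\psi=1$ outside a bounded set.

Two classes of examples illustrate the definition. The first consists of
Newton's equations $\dot q=v$, $\dot v=F(q)$, with at least two, and
possibly infinitely many, degrees of freedom. Let $\mu_0$ be a
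probability measure on the positions such that $F_k\in L^1(\mu_0)$ and
$\int\partial_kf\,\dd\mu_0=-\int fF_k\,\dd\mu_0$ for all $k$ and all test
functions $f$. Let $\mu$ be the product of $\mu_0$ and the standard
Gaussian law on the velocities. Integration by parts shows that $(v,F)$
is divergence-free. Take $M=2$ and $K=1$ in \eqref{eq:psi}. Each function
$\psi_l(v_1/\epsilon,v_2/\epsilon)$ carries one of the clocks
$\pm\arctan q_i$. Since $q$ and $v$ are independent,
\[
 \|1-\psi(v_1/\epsilon,v_2/\epsilon)\|_W
 \le C\epsilon^2+C\epsilon\,(\|F_1\|_1+\|F_2\|_1)\to0 .
\]
So local clocks exist, with no regularity of the force.

The second class consists of continuous fields on $\T^d\subset\R^{2d}$,
$d\ge2$, which are divergence-free for Lebesgue measure and whose zero
set has finite $(d-1)$-dimensional Hausdorff measure. By a partition of
unity, a smooth function supported away from the zero set is a finite sum
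of functions which carry a clock. Cover the zero set by finitely many
open balls centred on it, with radii $r_l\le\delta$ and
$\sum r_l^{d-1}\le C$. Let $f_l$ be a smooth cut-off which vanishes on
the $l$th ball, equals $1$ outside its double, and has gradient at most
$C/r_l$. By \eqref{eq:product}, $\|1-\prod f_l\|_W$ is at most a constant
times $\delta$ plus a constant times the supremum of $|b|$ on the doubled
balls. This tends to zero with $\delta$.

\section{Main result and proof by time change}\label{sec:main}

The selection theorem can now be stated in a line.

\begin{theorem}\label{thm:main}
Every divergence-free field with local clocks has a Markov flow.
\end{theorem}

\begin{remark}\label{rem:sharp}
The flow cannot in general be deterministic. \citet{Pa25} constructs a
bounded divergence-free field $u(t,x)$ on $[0,T]\times\T^d$ with no
measure-preserving selection of integral curves. Extend $u$ by zero to a
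longer interval, and then periodically. The autonomous field $(1,u)$ has
local clocks which depend on the first coordinate alone. A
measure-preserving flow for it would give a selection for $u$.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
There are four steps. After a change of coordinates, we cut a stationary
solution into passages, make the passages Markovian, and reassemble them.

\smallskip\noindent\emph{Step 1: coordinates.}
Choose finite sums $u_n$ of functions carrying a clock, with
$\|1-u_n\|_W\le2^{-n}$. Let $\rho\ge0$ be a bounded $C^1$ function with
bounded derivative, such that $\rho(0)=0$ and $\rho=1$ on
$[\frac12,\infty)$. Then $V=\sum_{n\ge1}\rho(1-u_n)$ belongs to $W$. Where
$V\le n$, one of $u_1,\dots,u_{n+1}$ exceeds $\frac12$. Multiply each
summand of each $u_n$ by twice the number of summands of $u_n$, and list
the resulting functions as $\chi_1,\chi_2,\dots$. We obtain integers
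$J(n)$ and clocks $h_j\in W$ such that, $\mu$-a.e.,
\begin{equation}\label{eq:cover}
 \max_{j\le J(n)}\chi_j>1\ \text{ on }\{V\le n\},\qquad
 Lh_j>0\ \text{ on }\{\chi_j\ne0\}.
\end{equation}
Replacing $h_j$ by $(1+e^{-h_j})^{-1}$, we may assume that $0<h_j<1$.

We may also assume that $V$ and all the $\chi_j$ and $h_j$ are coordinate
functions. To see this, let $\iota(x)$ be $x$ with Borel versions of
these functions adjoined as new coordinates. Replace $\mu$ by its image
under $\iota$, and adjoin $LV$, $L\chi_j$ and $Lh_j$ to $b$ as new
components. Approximating the new coordinates in $W$ by elements of $\cD$
shows that the extended field is divergence-free. If $X'$ is a Markov
flow for it, then its projection $X$ is a stationary solution for $b$.
Since $X'_0=\iota(X_0)$ a.s., $X$ is a Markov flow.

\smallskip\noindent\emph{Step 2: passages.}
Let $Z$ be any stationary solution. By Banach's indicatrix formula,
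\[
 \int_\R\E\,\#\{t\in[0,1]:\chi_j(Z_t)=a\}\,\dd a=\|L\chi_j\|_1<\infty .
\]
Fix $a_j\in(0,1)$ at which the integrand is finite, and define the cells
\[
 C_j=\{\chi_j>a_j\}\cap\bigcap_{l<j}\{\chi_l\le a_l\}.
\]
They are disjoint, and by \eqref{eq:cover} their union has full measure.

Call $t$ a switching time if there is no $j$ such that $Z_s\in C_j$ for
almost all $s$ near $t$. Almost surely these times form a locally finite
set. Indeed, on a compact interval $V(Z)\le n$ for some $n$, and there are
only finitely many times at which $\chi_j(Z)=a_j$ for some $j\le J(n)$.
Between consecutive such times the signs of $\chi_j(Z)-a_j$, $j\le J(n)$,
are constant. By \eqref{eq:cover} one of them is positive, so $Z$ stays
in one cell.

Let $U$ be uniform on $[0,1]$ and independent of $Z$. Cut the path at the
switching times and at the times $U+\Z$, and let $(R_n)_{n\in\Z}$ be the
increasing sequence of cuts. By a \emph{passage} we mean an integral
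curve $w:[0,\tau]\to E$ of $b$, where $\tau=\tau(w)\in[0,\infty)$. The
piece $Z^n$ of $Z$ between $R_n$ and $R_{n+1}$ is a passage which spends
almost all its time in one cell $C_j$; we say that it has type $j$. By
stationarity there are measures $N_j$ on passages such that
\begin{equation}\label{eq:campbell}
 \E\sum_{n:\,Z^n\text{ has type }j}G(R_n,Z^n)
 =\int\!\!\int_\R G(t,w)\,\dd t\,N_j(\dd w),\qquad G\ge0 .
\end{equation}
Each $N_j$ is finite, because at a switching time which starts a passage
of type $j$ we must have $\chi_l(Z)=a_l$ for some $l\le j$.

Let $f\ge0$ be Borel. The choice
$G(t,w)=\int_0^\tau\ind{0\le t+s<1}f(w_s)\,\dd s$ in \eqref{eq:campbell}
gives
\begin{equation}\label{eq:occupation}
 N_j\Big[\int_0^\tau f(w_s)\,\dd s\Big]=\int_{C_j}f\,\dd\mu .
\end{equation}
Since each piece ends where the next begins, the choices
$\ind{0\le t<1}f(w_0)$ and $\ind{0\le t+\tau<1}f(w_\tau)$ give
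\begin{equation}\label{eq:balance}
 \sum_jN_j[f(w_0)]=\sum_jN_j[f(w_\tau)]=:\int f\,\dd\pi .
\end{equation}
A piece which starts in $\{V\le n\}$ has type at most $J(n+1)$. Hence
\begin{equation}\label{eq:sigmafinite}
 \pi(V\le n)<\infty\qquad\text{for all }n.
\end{equation}

\smallskip\noindent\emph{Step 3: selection within a cell.}
We construct measures $\tilde N_j$ on passages which satisfy
\eqref{eq:occupation}, give $w_0$ and $w_\tau$ the same respective
distributions as $N_j$, and have the following property.
\begin{itemize}
\item[(M)] Under $\tilde N_j(\dd w)\ind{0\le t<\tau}\dd t$, the passages
$(w_s)_{0\le s\le t}$ and $(w_{t+s})_{0\le s\le\tau-t}$ are conditionally
independent given $w_t$.
\end{itemize}
Fix $j$ with $N_j\ne0$ and write $h=h_j$. By \eqref{eq:cover} and
\eqref{eq:occupation}, for $N_j$-a.e.\ $w$ the map $t\mapsto h(w_t)$ is
absolutely continuous with a.e.\ positive derivative, and takes values in
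$[0,1]$. Define $(Y_r)_{0\le r\le1}$ by $Y_{h(w_t)}=w_t$, extended by
constants to the left of $h(w_0)$ and to the right of $h(w_\tau)$. Put
\[
 m(r,y)=\frac{1}{Lh(y)}\quad\text{if }y\in C_j,\ Lh(y)>0,\ h(y)=r,
\]
and $m(r,y)=0$ otherwise. The substitution $r=h(w_s)$ yields
\[
 \int_0^{h(w_t)}f(Y_r)\,m(r,Y_r)\,\dd r=\int_0^tf(w_s)\,\dd s .
\]
Therefore $Y$ is an integral curve of $c(r,y)=m(r,y)b(y)$. If $\nu_r$
denotes the distribution of $Y_r$ under $N_j$, we also have
\begin{equation}\label{eq:speed}
 \int_0^1\!\!\int f(y)\,m(r,y)\,\nu_r(\dd y)\,\dd r=\int_{C_j}f\,\dd\mu .
\end{equation}
In particular $c$ satisfies \eqref{eq:integrable}. At this point we need
a selection which keeps all the marginals.

\begin{lemma}\label{lem:selection}
If \eqref{eq:integrable} holds and $\cC(\nu,c)$ is non-empty, then it
contains a law under which, for Lebesgue-a.e.\ $r$, the processes
$(Y_s)_{s\le r}$ and $(Y_s)_{s\ge r}$ are conditionally independent given
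$Y_r$.
\end{lemma}

We prove the lemma after the theorem. Applying it after normalising the
total mass, we obtain a finite measure $Q$ on integral curves of $c$,
with marginals $\nu_r$, which is Markov at almost every $r$. Under $Q$
let
\[
 A_r=\int_0^rm(s,Y_s)\,\dd s,\qquad\tau=A_1 .
\]
By \eqref{eq:speed}, $\tau<\infty$ a.e. Since
$\dd Y_r=b(Y_r)\,\dd A_r$, the path $Y$ is constant on every interval on
which $A$ is constant. So there is a unique continuous $w:[0,\tau]\to E$
with $w_{A_r}=Y_r$. The substitution $t=A_r$ shows that $w$ is a passage.
Let $\tilde N_j$ be its distribution. The end points $w_0=Y_0$ and
$w_\tau=Y_1$ have the required distributions, and \eqref{eq:occupation}
for $\tilde N_j$ follows from \eqref{eq:speed}.

To check (M), observe that by Fubini's theorem, under $Q(\dd Y)\dd r$ the
variables $(r,Y_{\cdot\wedge r})$ and $(r,Y_{\cdot\vee r})$ are
conditionally independent given $(r,Y_r)$. This remains so under
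$m(r,Y_r)Q(\dd Y)\dd r$, because the density is a function of the
conditioning variable. But under the latter measure $r=h(Y_r)$, so that
conditioning on $(r,Y_r)$ is the same as conditioning on $Y_r$. The map
$(Y,r)\mapsto(w,A_r)$ carries this measure to the one in (M), and the two
passages in (M) are functions of $(r,Y_{\cdot\wedge r})$ and
$(r,Y_{\cdot\vee r})$ respectively. This proves (M).

\smallskip\noindent\emph{Step 4: reassembly.}
We use a flow built under a function, as in \citet{AK42}. Let
$\tilde N=\sum_j\tilde N_j$. By \eqref{eq:balance} and
\eqref{eq:sigmafinite}, both end points have the $\sigma$-finite
distribution $\pi$ under $\tilde N$. Let $n^+(y,\dd w)$ and
$n^-(y,\dd w)$ be the probability kernels which disintegrate $\tilde N$
given $w_0=y$ and given $w_\tau=y$. Define a $\sigma$-finite measure
$\bQ$ on sequences $\bw=(w^n)_{n\in\Z}$ as follows. The passage $w^0$ has
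distribution $\tilde N$. Given $w^0$, draw $w^1,w^2,\dots$ successively
from $n^+$ at the end point of the preceding passage. Independently, draw
$w^{-1},w^{-2},\dots$ successively from $n^-$ at the starting point of
the following passage. Since
\[
 \tilde N(\dd w)\,n^+(w_\tau,\dd w')
 =\int\pi(\dd y)\,n^-(y,\dd w)\,n^+(y,\dd w')
 =\tilde N(\dd w')\,n^-(w'_0,\dd w),
\]
the measure $\bQ$ is invariant under the shift $\theta$ of sequences.

Set $S_0=0$ and $S_{n+1}-S_n=\tau(w^n)$. Let $\Xi(\bw)$ be the path which
follows $w^n$ during $[S_n,S_{n+1}]$. By \eqref{eq:occupation},
\[
 \Prob(\dd\bw,\dd s)=\bQ(\dd\bw)\,\ind{0\le s<\tau(w^0)}\,\dd s
\]
is a probability measure. Under $\Prob$ put $T_n=S_n-s$ and
$X_t=\Xi_{s+t}$. Then $X_0\sim\mu$, and $X$ is an integral curve of $b$ on
the union of the intervals $[T_n,T_{n+1}]$. For $G\ge0$ we have
\begin{equation}\label{eq:palm}
 \E\sum_{n\in\Z}G(T_n,\theta^n\bw)
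 =\int\bQ(\dd\bw)\int_{-S_{+\infty}}^{-S_{-\infty}}G(u,\bw)\,\dd u .
\end{equation}
Indeed, by shift invariance the $n$th term on the left is the part of the
right side with $S_{-n}\le-u<S_{1-n}$.

We claim that $T_n\to\pm\infty$ as $n\to\pm\infty$. Fix $R>0$. Taking
$G(u,\bw)=\int_0^{\tau(w^0)}\ind{|u+t|\le R}|LV|(w^0_t)\,\dd t$ in
\eqref{eq:palm}, we see that the integral of $|LV|(X_t)$ over the part of
$[-R,R]$ on which $X$ is defined has mean at most $2R\|LV\|_1$. So the
numbers $V(w^n_0)=V(X_{T_n})$ with $|T_n|\le R$ are a.s.\ bounded. On the
other hand, for every $K$, \eqref{eq:palm} and \eqref{eq:sigmafinite}
give
\[
 \E\,\#\{n:|T_n|\le R,\ V(w^n_0)\le K\}\le2R\,\pi(V\le K)<\infty .
\]
Hence $|T_n|\le R$ for only finitely many $n$, which proves the claim.

It follows that $S_{\pm\infty}=\pm\infty$ $\bQ$-a.e.\ on
$\{\tau(w^0)>0\}$. For $t\in\R$ and a path functional $F\ge0$, apply
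\eqref{eq:palm} with
$G(u,\bw)=\ind{0\le t-u<\tau(w^0)}F(\Xi_{t-u+\cdot})$. The result is
$\E F(X_{t+\cdot})=\E F(X)$, so $X$ is a stationary solution.

Finally, the law of $(w^0,s)$ is the sum over $j$ of the measures in (M),
and the $j$th of these is carried by $\{X_0\in C_j\}$. The cells are
disjoint, so the parts of $w^0$ before and after $s$ are conditionally
independent given $X_0$. Given $(w^0,s)$, the earlier and the later
passages are independent, with laws which depend only on the first and
the last point of $w^0$ respectively. Thus $X$ is a Markov flow.
\end{proof}

It remains to prove the lemma. The splicing operation below is familiar
from \citet{Ke72} and \citet{BJ22}. We combine it with a minimal compact
set and separate continuity, as in the idempotent lemma of \citet{El58},
and then with Baire's theorem.

\begin{proof}[Proof of Lemma~\ref{lem:selection}]
Write $\cC=\cC(\nu,c)$ and $\cF_r=\sigma(Y_s:s\le r)$. For $Q,Q'\in\cC$
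and $s\in[0,1]$, let $Q\otimes_sQ'\in\cC$ be the law which agrees with
$Q$ on $[0,s]$ and with $Q'$ on $[s,1]$, the two parts being
conditionally independent given $Y_s$.

This operation is continuous in each argument separately. Indeed, if $F$
and $G$ are bounded continuous functions of the two parts, then
$(Q\otimes_sQ')[FG]=Q[F\,u(Y_s)]$, where $u(Y_s)=Q'[G\,|\,Y_s]$. This is
continuous in $Q\in\cC$, as we see by approximating $u$ in $L^1(\nu_s)$
by bounded continuous functions. The products $FG$ determine a law and
$\cC$ is compact, so continuity in $Q$ follows. The argument for $Q'$ is
symmetric. By compactness and Zorn's lemma there is a minimal non-empty
closed set $\cK\subset\cC$ which is stable under all the operations
$\otimes_s$.

\smallskip\noindent\emph{The defect.}
For $r<t$ and bounded Borel $g$ let
\[
 d(Q;r,t,g)=\big\|Q[g(Y_t)\,|\,\cF_r]\big\|^2
           -\big\|Q[g(Y_t)\,|\,Y_r]\big\|^2 ,
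\]
with norms in $L^2(Q)$, and let $d=0$ for $r\ge t$. For $r<t$ this is the
squared norm of an orthogonal projection of $g(Y_t)$. Let $(t_i,g_i)$
enumerate the pairs in which $t\in(0,1]$ is rational and $g$ is the sine
or cosine of a finite rational combination of coordinates. These
functions $g$ span a dense subspace of each $L^2(\nu_t)$. Put
\[
 D(Q)=\sum_{i\ge1}2^{-i}\int_0^1d(Q;r,t_i,g_i)\,\dd r=D^+(Q)-D^-(Q),
\]
where $D^+$ and $D^-$ come from the two terms in $d$. We have
\[
 \big\|Q[g_i(Y_{t_i})\,|\,Y_r]\big\|^2
 =\sup_{\varphi\in C_b(E)}
   Q\big[2g_i(Y_{t_i})\varphi(Y_r)-\varphi(Y_r)^2\big],
\]
and the same formula holds for $\cF_r$ with $\varphi(Y_{\cdot\wedge r})$
in place of $\varphi(Y_r)$. So both terms are lower semicontinuous in
$(Q,r)$. By Fatou's lemma $D^+$ and $D^-$ are bounded lower
semicontinuous functions on $\cC$.

For bounded continuous $g$, compactness of $\cC$ gives
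$\|g(Y_{t'})-g(Y_t)\|\to0$ as $t'\downarrow t$, uniformly in $Q$. Together
with the projection property and density, this shows that for every $t$
and every bounded Borel $g$,
\begin{equation}\label{eq:allg}
 D(Q_n)\to0\quad\Longrightarrow\quad\int_0^1d(Q_n;r,t,g)\,\dd r\to0 .
\end{equation}

Splicing acts on the defect as follows:
\begin{equation}\label{eq:splice}
 d(Q\otimes_sQ';r,t,g)\le
 \begin{cases}
  d(Q';r,t,g),& r\ge s,\\
  d(Q;r,t,g),& r<s,\ t\le s,\\
  d(Q;r,s,u),& r<s<t,
 \end{cases}
\end{equation}
where $u(Y_s)=Q'[g(Y_t)\,|\,Y_s]$. For the first line, note that when
$s\le r<t$ the conditional expectation of $g(Y_t)$ given $\cF_r$ under the
spliced law is $Q'[g(Y_t)\,|\,Y_v,\ s\le v\le r]$. The second line is
immediate, and the third follows by conditioning first on $\cF_s$.

\smallskip\noindent\emph{The infimum of $D$ on $\cK$ is zero.}
Fix $n$ and $\epsilon>0$, and set
\begin{align*}
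 \delta(Q,r)&=\sum_{i\le n}d(Q;r,t_i,g_i),\\
 \Psi(Q,r)&=\sum_{i\le n}\Big(\ind{r<t_i}
   \big\|Q[g_i(Y_{t_i})\,|\,\cF_r]\big\|^2+\ind{r\ge t_i}\Big).
\end{align*}
Then $\Psi$ takes values in $[0,n]$, is non-decreasing in $r$, and
satisfies $\Psi(Q\otimes_sQ,s)=\Psi(Q,s)-\delta(Q,s)$. Start from any
$Q_0\in\cK$ and $s_0=1$. Given $Q_l$ and $s_l$, let
$H_l=\{r<s_l:\delta(Q_l,r)>\epsilon\}$, and stop if this set is empty.
Otherwise choose $s_{l+1}\in H_l$ within $2^{-l-1}\epsilon$ of $\sup H_l$,
and put $Q_{l+1}=Q_l\otimes_{s_{l+1}}Q_l$. Since
\[
 \Psi(Q_{l+1},s_{l+1})<\Psi(Q_l,s_l)-\epsilon,
\]
the procedure stops, at some $Q\in\cK$. By the first line of
\eqref{eq:splice}, splicing a law with itself at $s$ does not increase
$\delta$ on $[s,1]$. So $\delta(Q,r)\le\epsilon$ outside the intervals
$[s_{l+1},\sup H_l]$, whose total length is at most $\epsilon$. Hence
$D(Q)\le(n+1)\epsilon+2^{-n}$, which can be made arbitrarily small.

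\smallskip\noindent\emph{Laws of small defect are dense in $\cK$.}
Let $\cK_\epsilon$ be the closure of $\{Q\in\cK:D(Q)<\epsilon\}$, and let
$\cK'=\bigcap_{\epsilon>0}\cK_\epsilon$. This set is closed, and it is
non-empty by compactness. Let $Q\in\cK'$, and choose $Q_n\to Q$ in $\cK$
with $D(Q_n)\to0$. If $Q'\in\cK$ and $D(Q')<\epsilon$, then
\eqref{eq:allg} and \eqref{eq:splice} give
\[
 \limsup_nD(Q_n\otimes_sQ')\le D(Q')<\epsilon ;
\]
here it matters that the functions $u$ in \eqref{eq:splice} do not depend
on $n$. By continuity in the first argument,
$Q\otimes_sQ'\in\cK_\epsilon$. By continuity in the second, the same holds
for all $Q'\in\cK_\epsilon$. Thus $\cK'$ is stable under splicing, and
minimality forces $\cK'=\cK$.

\smallskip\noindent\emph{Conclusion.}
By Baire's theorem, a bounded lower semicontinuous function on a
non-empty compact metric space has a point of continuity. Let $Q$ be such
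a point for the restriction of $D^-$ to $\cK$. Choose $Q_n\to Q$ in $\cK$
with $D(Q_n)\to0$. Then
\[
 D(Q)\le\liminf_nD^+(Q_n)-\lim_nD^-(Q_n)=0 .
\]
So there is a set $\Lambda$ of full measure such that
$d(Q;r,t_i,g_i)=0$ for all $i$ and all $r\in\Lambda$. By density and
continuity of paths, $Q[g(Y_t)\,|\,\cF_r]=Q[g(Y_t)\,|\,Y_r]$ for all
$r\in\Lambda$, $t>r$ and bounded Borel $g$. By induction this extends to
products of functions of $Y_{r_1},\dots,Y_{r_n}$, where
$r<r_1<\dots<r_n$ all lie in $\Lambda$. As $\Lambda$ is dense, $Q$ is
Markov at every $r\in\Lambda$.
\end{proof}

\section{The Euler equation}\label{sec:euler}

On $\T^2=(\R/2\pi\Z)^2$ consider, for $\frac12<\gamma\le1$,
\begin{equation}\label{eq:euler}
 \partial_t\omega+u\cdot\nabla\omega=0,\qquad
 u=\nabla^\perp(-\Delta)^{-\gamma}\omega ,
\end{equation}
where $p^\perp=(p_2,-p_1)$. The case $\gamma=1$ is the Euler equation, and
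the other cases are the modified surface quasi-geostrophic equations.
Write $\omega=\sum\omega_ke^{ik\cdot x}$, with
$\omega_{-k}=\overline{\omega_k}$ and all indices in
$\Z^2\setminus\{0\}$. Then \eqref{eq:euler} reads $\dot\omega_k=b_k$, where
\begin{equation}\label{eq:fourier}
 b_k(\omega)=\sum_{p+q=k}\Gamma(p,q)\,\omega_p\omega_q,\qquad
 \Gamma(p,q)=\tfrac12(p^\perp\!\cdot q)\big(|p|^{-2\gamma}-|q|^{-2\gamma}\big).
\end{equation}
As coordinates on $E$ we take the real and imaginary parts of $\omega_k$,
for one $k$ from each pair $\pm k$. Under the enstrophy measure $\mu$
these are independent standard Gaussian variables; another value of the
variance amounts to rescaling time. As in \citet{AC90}, the series in
\eqref{eq:fourier} is understood in $L^2(\mu)$.

\begin{theorem}\label{thm:euler}
Let $\frac12<\gamma\le1$. There is a stationary, time-homogeneous Markov
process $(\omega(t))_{t\in\R}$ with marginal law $\mu$, whose paths are
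continuous in $H^{-1-\delta}(\T^2)$ for every $\delta>0$ and satisfy
\[
 \omega_k(t)=\omega_k(0)+\int_0^tb_k(\omega(s))\,\dd s
 \qquad\text{for all }k\text{ and }t .
\]
Its transition operators form a positivity preserving semigroup which
preserves constants and $\mu$. For $1\le p<\infty$ this semigroup is
strongly continuous on $L^p(\mu)$, and its generator extends the
Liouville operator $(L,\cD)$.
\end{theorem}

\begin{proof}
We first collect bounds on $b$, then show that finitely many of its
components are unlikely to be small together, and from this construct
local clocks. We use two facts about the second Wiener chaos
\citep[Chapters~5 and~6]{Ja97}. All $L^p$ norms with $2\le p<\infty$ are
equivalent on it. Each of its elements has the law of
$\sum_l\lambda_l(G_l^2-1)$, where the $G_l$ are independent standard
Gaussian variables and the $\lambda_l$ are the eigenvalues of the
associated symmetric Hilbert--Schmidt matrix.

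\smallskip\noindent\emph{Step 1: bounds.}
Let $p+q=k$ and, by symmetry, $|p|\le|q|$. Then
$|p^\perp\cdot q|\le|p||k|$ and
$1-(|p|/|q|)^{2\gamma}\le2(1-|p|/|q|)\le2|k|/|q|$. Hence
\begin{equation}\label{eq:gamma}
 |\Gamma(p,q)|\le|k|^2|p|^{1-2\gamma}|q|^{-1}
 \le|k|^2|p|^{-\gamma}|q|^{-\gamma}.
\end{equation}
Let $b^n_k$ be the sum in \eqref{eq:fourier} restricted to
$|p|,|q|\le2^n$. For fixed $k\ne0$, the products $\omega_p\omega_q$ are
centred, and they are orthogonal for distinct unordered pairs. Since
$\sum|p|^{-4\gamma}<\infty$, \eqref{eq:gamma} and the Cauchy--Schwarz
inequality show that $b^n_k$ converges in the second chaos, and that with
$\kappa=2\gamma-1>0$,
\begin{equation}\label{eq:tail}
 \|b_k\|_4\le C|k|^2,\qquad\|b_k-b^n_k\|_2\le C_k2^{-\kappa n}.
\end{equation}

The finite-dimensional field $(b^n_k)_{|k|\le2^n}$ has zero Lebesgue
divergence, because $b^n_k$ does not involve $\omega_{\pm k}$. It
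conserves $\sum_{|k|\le2^n}|\omega_k|^2$, because
$\int\omega\,u\cdot\nabla\omega\,\dd x=0$ for trigonometric polynomials.
So it is divergence-free for the Gaussian measure, and letting
$n\to\infty$ we recover the known fact that $b$ is divergence-free for
$\mu$.

By a cut-off, polynomials in finitely many coordinates belong to $W$. The
polynomial $b^n_k$ has at most $C4^n$ terms, with coefficients bounded by
$|k|^2$, and $L(\omega_p\omega_q)=b_p\omega_q+\omega_pb_q$. Thus
\eqref{eq:tail} gives the crude bound
\begin{equation}\label{eq:crude}
 \|Lb^n_k\|_2\le C_k2^{4n}.
\end{equation}

\smallskip\noindent\emph{Step 2: a bounded density.}
Fix an integer $M\ge2+20/\kappa$ and $M$ distinct real coordinates
$x_1,\dots,x_M$. Let $B=(Lx_1,\dots,Lx_M)$ be the vector of the
corresponding components of $b$. We claim that $B$ has a bounded density
on $\R^M$.

For $\xi\ne0$ we have $\xi\cdot B=\sum_kz_kb_k$, where the coefficients
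$z_k$ are not all zero but only finitely many are non-zero. In the
variables $\omega_p$ this quadratic form has the symmetric matrix
$(z_{p+q}\Gamma(p,q))$, with $z_0=0$. Each row and each column has
finitely many non-zero entries. There are infinitely many non-zero entries
in all, since $\Gamma(p,k-p)\ne0$ unless $p$ is parallel to $k$ or
$|p|=|k-p|$. So finitely many rows cannot span the others, and the form
has infinite rank. The same is then true in the real coordinates.

Order its eigenvalues $\lambda_l(\xi)$ by decreasing modulus. The function
$|\lambda_{2M+1}(\xi)|$ is continuous, homogeneous of degree one, and
positive for $\xi\ne0$. It is therefore at least $c|\xi|$ for some $c>0$,
and
\[
 \Big|\int e^{i\xi\cdot B}\,\dd\mu\Big|
 =\prod_l\big(1+4\lambda_l(\xi)^2\big)^{-1/4}
 \le\big(1+4c^2|\xi|^2\big)^{-(2M+1)/4}.
\]
The right side is integrable on $\R^M$, which proves the claim.

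\smallskip\noindent\emph{Step 3: local clocks.}
Let $B^n$ be the truncation of $B$ obtained from the $b_k^n$, and put
$\Delta_n=B^{n+1}-B^n$ and $\epsilon_n=2^{-\kappa n/2}$. Constants below do
not depend on $n$. By \eqref{eq:tail}, the $L^M$ norms of $B-B^n$ and
$\Delta_n$ are at most $C\epsilon_n^2$. Markov's inequality gives
\begin{equation}\label{eq:rare}
 \mu(|B-B^n|>\epsilon_n)+\mu(|\Delta_n|>\epsilon_n)\le C\epsilon_n^M .
\end{equation}
With Step~2 it follows that, for each fixed $R$,
\begin{equation}\label{eq:smallball}
 \mu(|B^n|\le R\epsilon_n)\le C_R\,\epsilon_n^M .
\end{equation}

Let $\eta:\R^M\to[0,1]$ be smooth, equal to $1$ on $\{|z|\le1\}$ and to
$0$ on $\{|z|\ge2\}$. Take $\psi_l$ and $\psi$ from \eqref{eq:psi}, with
$K=2/(1-2^{-\kappa/2})$. By \eqref{eq:rare} and \eqref{eq:smallball}, the
functions $1-\eta(\Delta_n/\epsilon_n)$ and $1-\psi(B^n/\epsilon_n)$, and
their images under $L$, vanish outside sets of measure at most
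$C\epsilon_n^M$. The chain rule, \eqref{eq:crude} and the Cauchy--Schwarz
inequality yield
\begin{equation}\label{eq:cutoffs}
 \|1-\eta(\Delta_n/\epsilon_n)\|_W+\|1-\psi(B^n/\epsilon_n)\|_W
 \le C2^{4n}\epsilon_n^{M/2-1}\le C2^{-n},
\end{equation}
the last inequality by the choice of $M$. Define
\[
 v_n=\prod_{j\ge n}\eta(\Delta_j/\epsilon_j),\qquad
 \chi_{n,l}=\psi_l(B^n/\epsilon_n)\,v_n,\qquad l=1,\dots,2M .
\]
By \eqref{eq:product} and \eqref{eq:cutoffs} these functions belong to
$W$, and
\[
 \Big\|1-\sum_l\chi_{n,l}\Big\|_W\le C2^{-n}.
\]
Almost everywhere on $\{v_n\ne0\}$ we have
$|B-B^n|\le\sum_{j\ge n}2\epsilon_j=K\epsilon_n$. On
$\{\psi_l(B^n/\epsilon_n)\ne0\}$ we have $\pm B^n_i>K\epsilon_n$, for an
index and a sign determined by $l$. Therefore $\pm B_i>0$ a.e.\ on
$\{\chi_{n,l}\ne0\}$, which says that $\chi_{n,l}$ carries the clock
$\pm x_i$. So $b$ has local clocks.

\smallskip\noindent\emph{Step 4: conclusion.}
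Theorem~\ref{thm:main} now provides a Markov flow $\omega(t)$. The
assertions about the semigroup follow from \eqref{eq:generator} and the
discussion before it, since each $b_k$ lies in every $L^p(\mu)$,
$p<\infty$. For the regularity of paths, \eqref{eq:tail} gives, for
$p\ge2$,
\[
 \E\sup_{0\le t\le1}|\omega_k(t)|^p
 \le\int\big(|\omega_k|^p+p|\omega_k|^{p-1}|b_k|\big)\,\dd\mu
 \le C_p|k|^2 .
\]
Hence $\E\sup_{0\le t\le1}|\omega_k(t)|^2\le C_p|k|^{4/p}$. Taking
$p>2/\delta$, we find that
$\sum_k|k|^{-2-2\delta}\sup_{0\le t\le1}|\omega_k(t)|^2<\infty$ a.s. So the
Fourier series converges in $H^{-1-\delta}$ uniformly on $[0,1]$, and by
stationarity on every bounded interval.
\end{proof}

We end with the relation to the deterministic problem. Suppose that
$(L,\cD)$ is essentially skew-adjoint in $L^2(\mu)$. Its closure then
generates a unitary group and has no proper dissipative extension, so the
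operators $P_t$ of Theorem~\ref{thm:euler} are unitary. Since
\[
 \E\big|f(\omega(t))-P_tf(\omega(0))\big|^2=\|f\|_2^2-\|P_tf\|_2^2,
\]
the state $\omega(t)$ is in that case a function of $\omega(0)$.
Theorem~\ref{thm:euler} shows that a Markov dynamics exists whether or
not this uniqueness property holds.

\end{document}
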